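\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage[colorlinks=true, linkcolor=black, citecolor=black]{hyperref}

\newcommand \al{\alpha}
\newcommand \la{\lambda}
\newcommand \ga{\gamma}
\newcommand \om{\omega}
\newcommand \Om{\Omega}
\newcommand \eps{\varepsilon}
\newcommand \CF{\mathcal{F}}
\newcommand \CK{\mathcal{K}}
\newcommand \CM{\mathcal{M}}
\newcommand \CO{\mathcal{O}}
\newcommand \CP{\mathcal{P}}
\newcommand \CS{\mathcal{S}}
\newcommand \Q{{\mathbb Q}}
\newcommand \R{{\mathbb R}}
\newcommand \Z{{\mathbb Z}}
\newcommand \SL{\operatorname{SL}}
\newcommand \vol{\operatorname{vol}}
\renewcommand \Re{\operatorname{Re}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

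\begin{document}

\pagestyle{myheadings} \markright{Error terms for SL(3)}

\title{Error terms in the Prime Geodesic Theorem for $\SL_3(\Z)$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\bf Abstract:} We prove the Prime Geodesic Theorem for the split Cartan subgroup and the group $\SL_3(\Z)$ with main term $\sim T_1^2T_2^2/24$ and error term $O((T_1T_2)^{103/58+\eps})$. No exponent below $3/2$ is possible. We reach $3/2$ under the Lindel\"of hypothesis for cubic fields, and unconditionally for smooth weights. We also show unconditionally that the asymptotic formula holds in boxes of essentially the smallest possible size.

\tableofcontents

\newpage
\section*{Introduction}

The Prime Geodesic Theorem for $\SL_2(\Z)$ is a statement on class numbers of real quadratic orders \cite{Sarnak}. For its error term see \cite{SY,Acosta}, and for short intervals see \cite{Byk}. Complex cubic orders were treated in \cite{DH} and cocompact groups of higher rank in \cite{Deitmar}. The totally real cubic case is the subject of \cite{DGS}, where an asymptotic formula without error term is stated. Dang and Li obtained a power saving with an unspecified exponent, for parallelotopes in the cocompact case \cite{DL2} and for Euclidean balls in the case of $\SL_n(\Z)$ \cite{DL1}. In this paper we study the true size of the error term in the setting of \cite{DGS}.

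Let $\CO$ be an order in a totally real cubic field $K$, with regulator $R(\CO)$. Its class number $h(\CO)$ is the number of lattices in $K$, up to scaling, whose ring of multipliers is $\CO$. For a unit $\la\ne\pm1$ of $\CO$, this is the number of conjugacy classes in $\SL_3(\Z)$ belonging to the pair $(\CO,\pm\la)$, which is the multiplicity used in \cite{DGS}. Order the conjugates of $\la$ so that $|\la_1|\ge|\la_2|\ge|\la_3|$ and put
$$
\al_1=\frac{|\la_1\la_3|}{|\la_2|^2},\qquad \al_2=\left(\frac{|\la_2|}{|\la_3|}\right)^2 .
$$
For a function $w$ let
$$
\vartheta(w)=\sum_{(\CO,\pm\la)}R(\CO)\,h(\CO)\,w(\al_1,\al_2),
$$
where the pairs are taken up to isomorphism. If $w$ is the indicator function of $(1,T_1]\times(1,T_2]$, we write $\vartheta(T_1,T_2)$. Finally, let $D_K$ be the discriminant of $K$ and let $L(s,K)=\zeta_K(s)/\zeta(s)$.

\medskip
{\bf Theorem A.} (Prime Geodesic Theorem with error term) Consider the assertion that for every $\eps>0$, uniformly in $T_1\ge1$ and $T_2\ge2$,
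$$
\vartheta(T_1,T_2)=\frac1{24}(T_1^2-1)(T_2-1)(T_2+3)+O\left((T_1T_2)^{\theta+\eps}\right).
$$
\begin{enumerate}[\rm(a)]
\item It holds with $\theta=\frac{103}{58}=1.775\ldots$
\item Let $0\le\mu\le\frac14$ and suppose that for all totally real cubic fields
\begin{equation}\label{mu}
L(\tfrac12+it,K)\ll_\eps D_K^{\mu+\eps}(1+|t|)^{O(1)}.
\end{equation}
Then it holds with $\theta=\frac32+\frac43\mu$. In particular, the Lindel\"of hypothesis gives $\theta=\frac32$.
\item It is false for every $\theta<\frac32$, even if $T_1$ and $T_2$ are both required to be large.
\end{enumerate}

The leading term $T_1^2T_2^2/24$ corrects the term $\frac{16}{\sqrt3}T_1T_2$ given in the arXiv version of \cite{DGS}. Note that $\al_1\al_2$ is the character $a^\rho$ of the split torus, whereas volumes grow like $a^{2\rho}$.

Parts (b) and (c) identify the optimal exponent under the Lindel\"of hypothesis. We are not able to reach it unconditionally. If no $\zeta_K$ vanishes in $\Re s>\sigma_0$, then $L(s,K)\ll(D_K(1+|t|))^\eps$ to the right of $\sigma_0$, and the functional equation and convexity give \eqref{mu} with $\mu=(2\sigma_0-1)/4$. Hence one may take $\theta=(7+4\sigma_0)/6$, which is $\frac74$ for $\sigma_0=\frac78$. A zero-free half-plane for all number fields is announced in the preprint \cite{Liu}, following the half-plane $\Re s>\frac78$ announced for Dirichlet $L$-functions in \cite{OAI}. Our proofs do not use these preprints.

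The next two results need no hypothesis. Put
$$
\CM(w)=\frac16\iint w(t_1,t_2)\Big(\sum_\pm\big[(t_1^2t_2^2)^{\pm1}+(t_1^2t_2)^{\pm1}+t_2^{\pm1}\big]-6\Big)\frac{dt_1\,dt_2}{t_1t_2}.
$$

{\bf Theorem B.} (Smooth weights) Let $w_0$ be a smooth function supported in $[1,2]^2$ and let $w(t_1,t_2)=w_0(t_1/T_1,t_2/T_2)$ with $T_1\ge1$, $T_2\ge2$. Then
$$
\vartheta(w)=\CM(w)+O_{w_0,\eps}\left((T_1T_2)^{3/2+\eps}\right).
$$

{\bf Theorem C.} (Small boxes) For every $\eps_0>0$ there is $\eta>0$ with the following property. Let $T_1\ge1$, $T_2\ge2$ and
$$
\frac{(T_1T_2)^{\eps_0}}{T_1^{2/3}T_2^{1/2}}\le\delta_1\le1,\qquad
\frac{(T_1T_2)^{\eps_0}}{T_1^{1/3}T_2^{1/2}}\le\delta_2\le1 .
$$
Then the indicator function $w$ of $(T_1,(1+\delta_1)T_1]\times(T_2,(1+\delta_2)T_2]$ satisfies
$$
\vartheta(w)=\CM(w)\left(1+O\left((T_1T_2)^{-\eta}\right)\right).
$$
This fails if $(T_1T_2)^{\eps_0}$ is replaced by a small constant.

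\medskip
Theorem C is a rank two analogue of Bykovski\u\i's theorem \cite{Byk}.

We do not use the trace formula. As in \cite{Byk,SY}, class numbers are expressed by zeta values, here those of Yun \cite{Yun}. We then apply Poisson summation to the coefficients of the characteristic polynomial. This step is due to Altu\u g \cite{Altug} for $\mathrm{GL}_2$ and to Deng and Espinosa \cite{DE} for $\mathrm{GL}_3$. The latter authors evaluate the zero frequency and leave the estimation of the other frequencies open. Our main new ingredient is such an estimate, Proposition \ref{prop-main}. It rests on the observation that the exponential sums which occur are Kloosterman fractions in the norm of an ideal.

Throughout, $e(x)=e^{2\pi ix}$, $\tau$ is the divisor function, and $\eps>0$ is arbitrarily small and may change from line to line. We fix a smooth function $\psi\ge0$, supported in $[\frac12,2]$, with $\sum_{j\in\Z}\psi(x/2^j)=1$ for $x>0$.

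\section{Zeta functions of cubic orders}
\subsection*{The class number formula}

To a point $(a,b)$ we attach the polynomial $f=x^3-ax^2+bx-1$, of discriminant
$$
\Delta=a^2b^2-4a^3-4b^3+18ab-27 .
$$
If $\Delta\ge0$, we define $\al_1,\al_2$ by means of the roots of $f$. Let $\CF$ be the set of integral irreducible $f$ with $\Delta>0$. For $f\in\CF$ let $K=\Q[x]/(f)$ and $H(f)=\sum R(\CO)h(\CO)$, summed over the orders of $K$ which contain $x$. Exactly one of the units $\pm\la$ has norm one, so
$$
\vartheta(w)=\sum_{f\in\CF}H(f)\,w(\al_1,\al_2).
$$

\begin{definition}
For any $(a,b)\in\Z^2$ let $r_f(m)$ be the number of ideals of index $m$ in $\CO_f=\Z[x]/(f)$ and let $\zeta_f(s)=\sum_m r_f(m)m^{-s}$. With $\Gamma_\R(s)=\pi^{-s/2}\Gamma(s/2)$ put
$$
\tilde\om(s)=(2s-1)\Gamma_\R(s)^3,\qquad \om(x)=\frac1{2\pi i}\int_{(2)}\tilde\om(s)x^{-s}\,ds,
$$
and for $N\ge1$,
$$
S_f(N)=\frac1N\sum_{m\ge1}r_f(m)\,\om(m/N).
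$$
\end{definition}

Note that $\tilde\om(1)=1$ and that $x^j\om^{(j)}(x)\ll x^{-\sigma}$ for all $j\ge0$ and $\sigma>0$.

\begin{proposition}\label{prop-cnf}
For $f\in\CF$ the residue of $\zeta_f$ at $s=1$ equals $\kappa_f=4H(f)/\sqrt\Delta$. For $\frac12\le\sigma<1$ one has
\begin{equation}\label{tail}
S_f(N)-\kappa_f=\frac1{2\pi i}\int_{(\sigma)}\zeta_f(s)\,\tilde\om(s)N^{s-1}\,ds.
\end{equation}
Moreover, $S_f(\sqrt\Delta)=\kappa_f$.
\end{proposition}

\begin{proof}
The trace dual $\CO_f^\vee=f'(x)^{-1}\CO_f$ is isomorphic to $\CO_f$. So Theorems 1.2 and 2.5 of \cite{Yun} say that $\zeta_f/\zeta_K$ is a Dirichlet polynomial and that $\Lambda_f(s)=\Delta^{s/2}\Gamma_\R(s)^3\zeta_f(s)$ is invariant under $s\mapsto1-s$.

To compute the residue we count submodules of $\CO_f^\vee$. Let $L\subset K$ be a lattice with ring of multipliers $\CO\supset\CO_f$ and covolume $\vol(L)$. The submodules which are multiples of $L^\vee$ are the $\al L^\vee$ with $0\ne\al\in L/\CO^\times$. Their indices are $|N(\al)|\sqrt\Delta/\vol(L)$. By Dirichlet's lattice point count, the number of such $\al$ with $|N(\al)|\le X$ is asymptotic to $4R(\CO)X/\vol(L)$. Summing over the classes of $L$ gives the residue.

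Formula \eqref{tail} follows by Mellin inversion and a contour shift. For $N=\sqrt\Delta$ the integrand is $\Delta^{-1/2}(2s-1)\Lambda_f(s)$. It is odd under $s\mapsto1-s$, so its integral over $\Re s=\frac12$ vanishes.
\end{proof}

The last identity is Friedman's formula for the regulator \cite{Friedman}, applied to $\CO_f$.

\subsection*{Ideals and matrices}

For $n_1,n_2\ge1$ consider the matrices
\begin{equation}\label{hess}
\ga=\begin{pmatrix}r&u&v\\ n_1&u'&v'\\ 0&n_2&t\end{pmatrix}\in\SL_3(\Z).
\end{equation}
The group of integral upper unitriangular matrices acts on them by conjugation. Let $\nu_f(n_1,n_2)$ be the number of orbits with characteristic polynomial $f$, and let $\rho_f(n)$ be the number of roots of $f$ modulo $n$.

\begin{lemma}\label{lem-hess}
\begin{enumerate}[\rm(a)]
\item $r_f(m)=\sum_{m=n_1n_2^2n_3^3}\nu_f(n_1,n_2)$.
\item The number $\nu_f(n_1,n_2)$ depends only on $f$ modulo $n_1n_2$. If $n$ is prime to $n_0n_2$, then $\nu_f(n_0n,n_2)=\nu_f(n_0,n_2)\nu_f(n,1)$.
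\item Each orbit contains exactly one matrix with $r$ in a prescribed system of residues modulo $n_1$ and $(u,u')$ in a prescribed system of residues modulo $n_2$. The second system may depend on $r$.
\item $\nu_f(n_1,n_2)\le\rho_f(n_1)\,n_2\,\tau(n_2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
An ideal of finite index has a $\Z$-basis $g_0,g_1,g_2$ with $\deg g_i=i$ and positive leading coefficients. This basis is unique up to a unitriangular change. Multiplication by $x$ has a matrix of the form \eqref{hess} in it. If $n_3$ is the leading coefficient of $g_2$, then
$$
g_0=n_1n_2n_3,\quad g_1=n_2n_3(x-r),\quad g_2=n_3\big((x-r)(x-u')-n_1u\big).
$$
Conversely, for any $n_3\ge1$ and any $\ga$ with characteristic polynomial $f$, these polynomials span an ideal of index $n_1n_2^2n_3^3$, because $(x-t)g_2-v'g_1-vg_0=n_3f$. This proves (a). The ideals with $n_3=1$ contain $n_1n_2$, and (b) follows from this and the Chinese remainder theorem.

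Adding a multiple of $g_0$ to $g_1$ moves $r$ freely in its class modulo $n_1$. Adding multiples of $g_0$ and $g_1$ to $g_2$ fixes $r$ and moves $(u,u')$ freely in its class modulo $n_2$. This proves (c).

For (d), note that $f(r)=n_1((t-r)u-n_2v)$. So there are at most $\rho_f(n_1)$ choices for $r$. Given $r$ and $u'$, the trace determines $t$, and there are at most $\gcd(t-r,n_2)$ choices for $u$. After that, $f$ determines $v$ and $v'$. The sum of these gcds over $u'$ modulo $n_2$ is at most $n_2\tau(n_2)$.
\end{proof}

For $f\in\CF$ put $P_f=\zeta_f/\zeta_K$. Let $q_f$ be the largest integer whose square divides both $b^3-27$ and $b^2-3a$. It exists because $(a,b)\ne(3,3)$.

\begin{lemma}\label{lem-local}
\begin{enumerate}[\rm(a)]
\item If $\Delta\ne0$, then $S_f(N)\ll(N|\Delta|)^\eps$. In particular, $\kappa_f\ll\Delta^\eps$ for $f\in\CF$.
\item If $f\in\CF$ and $\Re s\ge\frac12+\eps$, then $P_f(s)\ll\Delta^\eps q_f^{1/2}$.
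\end{enumerate}
\end{lemma}

\begin{proof}
If $p\nmid\Delta$, then $\CO_f$ is maximal at $p$, so the Euler factor of $\zeta_f(\sigma)$ is at most $(1-p^{-\sigma})^{-3}$ and that of $P_f$ is $1$. For $p\mid\Delta$ and $\sigma\ge\frac12+\eps$, Lemma \ref{lem-hess} bounds the Euler factor of $\zeta_f(\sigma)$ by
$$
C_\eps\sum_{j\ge0}\rho_f(p^j)p^{-j\sigma}.
$$
The trivial bound $\rho_f(p^j)\le p^j$ now gives $\zeta_f(1+\eps)\ll|\Delta|^\eps$, and (a) follows.

For (b) it suffices to show that $\rho_f(p^j)\le3p^{(j+v)/2}$, where $p^v$ exactly divides $q_f$. Let $\delta$ be the largest $p$-adic distance between two roots of $f$. The reciprocals of the roots have the same mutual distances. In terms of their elementary symmetric functions, $b^2-3a=e_1^2-3e_2$ and $b^3-27=e_1^3-27e_3$. Both polynomials lie in the square of the ideal generated by the differences of the variables. Hence $\delta^2\ge p^{-2v-1}$.

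Let $x\in\Z_p$ with $|f(x)|_p\le p^{-j}$. Some root has distance at least $\delta$ from $x$. So the nearest root has distance at most $(p^{-j}/\delta)^{1/2}\le p^{1/4-(j-v)/2}$. Two such $x$ with the same nearest root differ by at most this amount. As valuations on $\Z_p$ are integers, they differ by at most $p^{-(j-v)/2}$. This gives the claim.
\end{proof}

\section{Poisson summation}
\subsection*{Exponential sums}

For $h,k\in\Z$ and $q=n_1n_2$ put
$$
G(n_1,n_2;h,k)=\frac1q\sum_{a,b\bmod q}\nu_f(n_1,n_2)\,e\Big(\frac{ha+kb}q\Big).
$$

\begin{lemma}\label{lem-G}
One has
$$
G(n_1,n_2;h,k)=\sum_{r,t}e(\ell_{r,t}/q),
$$
where $r$ runs over the units modulo $n_1$ with $n_1\mid h+kr$ and $t$ runs over the units modulo $n_2$ with $n_2\mid h+kt$. Here $\ell_{r,t}=ha+kb$ for a point $(a,b)$ depending only on $n_1,n_2,r,t$, and
\begin{equation}\label{cubic}
hk\,\ell_{r,t}+h^3+k^3\equiv0\pmod q .
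\end{equation}
For $d=\gcd(h,k)\ne0$ the sum has at most $\gcd(d,n_1)\gcd(d,n_2)$ terms.
\end{lemma}

\begin{proof}
In \eqref{hess} the entry $r$ is prime to $n_1$. Choose $r',r''$ with $rr''-n_1r'=1$. Then
$$
\ga=\begin{pmatrix}r&r'&0\\ n_1&r''&0\\0&0&1\end{pmatrix}
\begin{pmatrix}1&y&z\\0&t'&t''\\0&n_2&t\end{pmatrix},\qquad tt'-n_2t''=1,
$$
and the characteristic polynomial is given by
$$
a=r+t+r''t'+n_1y,\qquad b=rt+r''+t'+n_1ty-n_1n_2z .
$$
By Lemma \ref{lem-hess}(c), the orbits are parametrized by a unit $r$ modulo $n_1$, a unit $t'$ modulo $n_2$, a residue $y$ modulo $n_2$, and integers $z$ and $t$ with $tt'\equiv1\pmod{n_2}$.

As $z$ and $t$ vary, $(a,b)$ runs once through a coset of the lattice spanned by $n_2(1,r)$ and $(0,q)$. This coset has $n_1$ elements modulo $q$. The sum over it vanishes unless $n_1\mid h+kr$, and in that case its terms are all equal. Increasing $y$ by one adds $n_1(1,t)$ to $(a,b)$. So the sum over $y$ gives the condition $n_2\mid h+kt$ and a factor $n_2$. This proves the formula.

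The left side of \eqref{cubic} equals $\det(h+k\ga)$. Its expansion is
$$
(h+kr)(h+ku')(h+kt)-k^2n_2v'(h+kr)-k^2n_1u(h+kt)+k^3n_1n_2v,
$$
and each term is divisible by $q$. Finally, the congruence $n_1\mid h+kr$ has either no solution or $\gcd(k,n_1)=\gcd(d,n_1)$ solutions, and likewise for $t$.
\end{proof}

In particular, the mean value of $r_f(m)$ over $(a,b)$ modulo $m$ is
$$
\bar r(m)=\sum_{m=n_1n_2^2n_3^3}\frac{\varphi(n_1)\varphi(n_2)}{n_1n_2},\qquad
\sum_m\frac{\bar r(m)}{m^s}=\frac{\zeta(s)\zeta(2s)\zeta(3s)}{\zeta(s+1)\zeta(2s+1)},
$$
in agreement with \cite{DE}. This series has residue $1$ at $s=1$. Since $\tilde\om(\frac12)=0$, we may shift the contour to $\Re s=\frac12$ and get
\begin{equation}\label{mean}
\frac1N\sum_m\bar r(m)\,\om(m/N)=1+O(N^{-1/2}).
\end{equation}

The next lemma describes $G$ as a function of $n_1$. A bar denotes the inverse modulo the denominator.

\begin{lemma}\label{lem-recip}
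Let $hk\ne0$ and write $(h,k)=d(h_0,k_0)$ with $d=\gcd(h,k)$. Given $n_0$ and $n_2$, there are at most $\gcd(d,n_0)\gcd(d,n_2)$ integers $J_i$ such that for all $n$ prime to $hkn_0n_2$,
$$
G(n_0n,n_2;h,k)=e\Big(-\frac{h^3+k^3}{hk\,n_0n_2\,n}\Big)\sum_ie\Big(\frac{J_i\bar n}{hk}\Big).
$$
They satisfy $\gcd(J_i,hk)\le d^2\gcd(d,h_0k_0)$.
\end{lemma}

\begin{proof}
Put $q_0=n_0n_2$ and write $G(n_0,n_2;h,k)=\sum_ie(\ell_i/q_0)$ as in Lemma \ref{lem-G}. Define $J_i$ by $hk\ell_i+h^3+k^3=q_0J_i$. The sum $G(n,1;h,k)$ has exactly one term $e(\ell/n)$. By Lemma \ref{lem-hess}(b) and the Chinese remainder theorem,
$$
G(n_0n,n_2;h,k)=G(n_0,n_2;\bar nh,\bar nk)\,G(n,1;\bar q_0h,\bar q_0k)=\sum_ie\Big(\frac{\ell_i'}{q_0n}\Big),
$$
where $\ell_i'\equiv\ell_i\pmod{q_0}$ and $\ell_i'\equiv\ell\pmod n$. The number $hk\ell_i'+h^3+k^3$ is divisible by $n$ and is congruent to $q_0J_i$ modulo $q_0hk$. So it equals $q_0nJ_i'$ with $J_i'\equiv J_i\bar n\pmod{hk}$. Dividing by $hkq_0n$ gives the formula. Finally, $\gcd(J_i,hk)$ divides $\gcd(h^3+k^3,hk)=d^2\gcd(d,h_0k_0)$.
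\end{proof}

\begin{lemma}\label{lem-weil}
Let $g$ be supported in $[X/2,2X]$ with $g^{(j)}\ll X^{-j}$ for $j\le2$. Let $c,c'\ge1$ and $J$ be integers, let $\Phi\in\R$, and put $Y=1+|\Phi|/X$. Then
$$
\sum_{\gcd(n,cc')=1}g(n)\,e\Big(\frac{J\bar n}c+\frac\Phi n\Big)\ll(cc')^\eps\Big(X\,\frac{\gcd(J,c)}c+\sqrt{cY}\Big).
$$
\end{lemma}

\begin{proof}
M\"obius inversion reduces the claim to $c'=1$, because extracting a divisor from $n$ changes neither $Y$ nor $\gcd(J,c)$. By Poisson summation the sum equals
$$
\frac1c\sum_{m\in\Z}S(m,J;c)\,I(m),\qquad I(m)=\int g(x)\,e\Big(\frac\Phi x-\frac{mx}c\Big)dx .
$$
For $m=0$ the Kloosterman sum is a Ramanujan sum, which is bounded by $\gcd(J,c)$. For $m\ne0$ we use Weil's bound $|S(m,J;c)|\le\tau(c)\sqrt{c\gcd(m,c)}$. Put $m_0=cY/X$. The second derivative test, together with two integrations by parts when $|m|/m_0$ is large, gives
$$
I(m)\ll XY^{-1/2}(1+|m|/m_0)^{-2}.
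$$
It remains to note that $\sum_{m\ne0}\gcd(m,c)(1+|m|/m_0)^{-2}\ll\tau(c)m_0$ for every $m_0>0$.
\end{proof}

\subsection*{The non-zero frequencies}

From now on $A,B\ge1$ are parameters with
$$
B\ll A\ll B^2,\qquad Q=AB\ge2 .
$$
In the applications, $A$ and $B$ are the sizes of $|\la_1|$ and $|\la_3|^{-1}$. Note that $\Delta\ll Q^2$ if $a\ll A$ and $b\ll B$.

\begin{definition}
Let $1\le Z\le\sqrt Q$. A \emph{tile of level $Z$} is a system of affine coordinates
$$
\xi=\frac{a-a_0-\beta(b-b_0)}U,\qquad \eta=\frac{b-b_0}V
$$
with $a_0\ll A$, $b_0\ll B$, $\beta\ll A/B$, $U=A/Z$ and $B/Z\ll V\ll B/\sqrt Z$. A smooth function is \emph{adapted} to the tile if it is supported in $\xi,\eta\ll1$ and each of its derivatives in $\xi,\eta$ is $O(1)$.
\end{definition}

\begin{proposition}\label{prop-main}
Fix a tile of level $Z$ and let $1\le M\le Q^3$. Let $w(\xi,\eta,z)$ be smooth, with bounded derivatives and support in $\xi,\eta\ll1$, $\frac12\le z\le2$. Then
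\begin{multline*}
\frac1M\sum_m\Big(\sum_{a,b}r_f(m)\,w\big(\xi,\eta,\tfrac mM\big)-\bar r(m)\iint w\big(\xi,\eta,\tfrac mM\big)\,da\,db\Big)\\
\ll Q^\eps\Big(\frac{MZ^{3/2}}{Q^{1/2}}+\frac{Q^{1/2}}{Z^{1/2}}\Big).
\end{multline*}
\end{proposition}

\begin{proof}
Let $\hat w$ be the Fourier transform of $w$ in the first two variables. Write $q=n_1n_2$ and $m=n_1n_2^2n_3^3$. By Poisson summation the left side equals
$$
\frac{UV}M\sum_{n_1,n_2,n_3}\frac1q\sum_{(h,k)\ne0}G(n_1,n_2;h,k)\,e\Big(-\frac{ha_0+kb_0}q\Big)\,\hat w\Big(\frac{Uh}q,\frac{V(k+\beta h)}q,\frac mM\Big).
$$
The conditions on $A,B,U,V$ show that both $V$ and $UV^{-1/2}$ are $O(\sqrt{Q/Z})$. We split the sum into three parts.

\emph{The terms with $h=0$.} Here $|G|\le q$, and $G$ vanishes unless $n_1$ and $n_2$ both divide $k$. In that case $k/q=j/g$ with $g=\gcd(n_1,n_2)$ and an integer $j\ne0$. The sum of $|\hat w|$ over $j$ is $O((g/V)^{3/2})$. So these terms contribute
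$$
\ll\frac{UV^{-1/2}}M\sum_{n_1n_2^2n_3^3\le2M}g^{3/2}\ll\frac{UV^{-1/2}}M\sum_{g\ge1}g^{3/2}\frac M{g^3}\ll UV^{-1/2}.
$$

For $h\ne0$ we fix $n_2,n_3$ and put $X=M/(n_2^2n_3^3)$ and $q_*=Xn_2$. Then $n_1\asymp X$ and $q\asymp q_*$, so the factor in front of the sum is of size $UV/(Mq_*)$. Up to a negligible error, $(h,k)$ may be restricted to the parallelogram
$$
\CP:\qquad |h|\le D:=Q^\eps q_*/U,\qquad |k+\beta h|\le Q^\eps q_*/V .
$$
Write $(h,k)=d(h_0,k_0)$ with $(h_0,k_0)$ primitive, so that $d\le D$. Put $d_*=q_*/\sqrt{UV}$. A symmetric convex set of area $\al$ contains $O(1+\al)$ primitive vectors. Indeed, either its lattice points are collinear or there are $O(\al)$ of them. So for given $d$ there are
\begin{equation}\label{prim}
\ll Q^\eps(1+d_*^2/d^2)
\end{equation}
choices of $(h_0,k_0)$. We shall repeatedly use the bound $\sum_{d\le D}\gcd(d,n)\le D\tau(n)$.

\emph{The terms with $h\ne0$ for which $k=0$ or $d>d_*$.} There are $O(Q^\eps)$ of these frequencies for each $d$. The trivial bound from Lemma \ref{lem-G} shows that they contribute
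$$
\ll Q^\eps\frac{UV}{Mq_*}\sum_{d\le D}\gcd(d,n_2)\sum_{n_1\le2X}\gcd(d,n_1)\ll Q^\eps\frac{UVDX}{Mq_*}\ll Q^\eps\frac V{n_2^2n_3^3}.
$$

\emph{The terms with $hk\ne0$ and $d\le d_*$.} Write $n_1=n_0n$, where $n$ is prime to $hkn_2$ and every prime factor of $n_0$ divides $hkn_2$. There are $O(Q^\eps)$ choices of $n_0\le2X$. For each of them we insert Lemma \ref{lem-recip} and apply Lemma \ref{lem-weil} to the sum over $n$, which has length $X/n_0$. The weight is $(q_*/q)\hat w$. It has the required derivative bounds because $\hat w$ is a Schwartz function. We have $c=|hk|$ and
$$
Y=1+\frac1{q_*}\Big|ha_0+kb_0+\frac{h^3+k^3}{hk}\Big| .
$$
On $\CP$ one has $h\ll Q^\eps q_*Z/A$ and $k\ll Q^\eps q_*Z/B$. Therefore
$$
cY\ll Q^\eps q_*^2Z^3\Big(\frac1{AB}+\frac1{A^3}+\frac1{B^3}\Big)\ll Q^\eps\,\frac{q_*^2Z^3}Q .
$$
Since $\gcd(d,n_0)\le\min(d,n_0)$, the sum over $n_1$ is
$$
\ll Q^\eps\gcd(d,n_2)\Big(X\,\frac{\gcd(d,h_0k_0)}{|h_0k_0|}+d\,\frac{q_*Z^{3/2}}{Q^{1/2}}\Big).
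$$
In the first term we use $\gcd(d,n_2)\le n_2$ and sum over $d\le D$, then over $h_0$ and $k_0$. Its contribution is
$$
\ll Q^\eps\frac{UV}{Mq_*}\,n_2XD\ll Q^\eps\frac V{n_2n_3^3}.
$$
By \eqref{prim}, the contribution of the second term is
$$
\ll Q^\eps\frac{UV}{Mq_*}\cdot\frac{q_*Z^{3/2}}{Q^{1/2}}\,d_*^2\sum_{d\le d_*}\frac{\gcd(d,n_2)}d\ll Q^\eps\frac{MZ^{3/2}}{Q^{1/2}\,n_2^2n_3^6}.
$$
Summation over $n_2,n_3\le2M$ finishes the proof.
\end{proof}

\begin{corollary}\label{cor-tile}
Let $W$ be adapted to a tile of level $Z$ and let $1\le N_0\le Q^2$. Let $N=N(a,b)$ be such that, on the support of $W$, the quotient $N/N_0$ is $\asymp1$ and has bounded derivatives in $\xi,\eta$. Then
$$
\sum_{a,b}W(a,b)\,S_f(N)=\iint W\,da\,db+O\Big(Q^\eps\Big(\frac{N_0Z^{3/2}}{Q^{1/2}}+\frac{Q^{1/2}}{Z^{1/2}}\Big)+\frac{UV}{N_0^{1/2}}\Big).
$$
\end{corollary}

\begin{proof}
Insert the partition of unity $\psi(m/M)$, $M=1,2,4,\dots$. The terms with $M>N_0Q^\eps$ are negligible. For the others, apply Proposition \ref{prop-main} to $W\cdot(M/N)\,\om(zM/N)\,\psi(z)$. The main terms add up to the stated one by \eqref{mean}.
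\end{proof}

\section{The large sieve}
\subsection*{Cubic fields}

The function $L(s,K)$ is the Artin $L$-function of a two-dimensional self-dual representation $\pi_K$ of conductor $D_K$. Write
$$
L(s,K)=\sum_mc_K(m)m^{-s}=\prod_p\big(1-c_K(p)p^{-s}+\chi_K(p)p^{-2s}\big)^{-1},
$$
and extend $\chi_K$ completely multiplicatively. The following inequality is of the type introduced by Duke and Kowalski \cite{DK}. The use of Cauchy's identity in its proof is taken from \cite{TZ}.

\begin{lemma}\label{lem-sieve}
Let $\CK$ be a set of pairwise non-isomorphic totally real cubic fields with $D_K\ll Q^2$, and let $1\le X\le Q^{O(1)}$. For arbitrary complex numbers $z(d,m)$,
$$
\sum_{K\in\CK}\Big|\sum_{d^2m\le X}z(d,m)\chi_K(d)c_K(m)\Big|^2\ll Q^\eps\big(X+Q^4|\CK|\big)\sum_{d,m}|z(d,m)|^2 .
$$
\end{lemma}

\begin{proof}
By duality it suffices to show that
$$
\sum_{d,m}\chi_K(d)\chi_{K'}(d)\,c_K(m)c_{K'}(m)\,e^{-d^2m/X}
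$$
is $O(XQ^\eps)$ for $K=K'$ and $O(Q^{4+\eps})$ for $K\ne K'$. The first bound follows from $|c_K(m)|\le\tau(m)$.

Let $K\ne K'$. By Cauchy's identity, the Dirichlet series in $d^2m$ attached to this sum has the Euler factors $\prod_{i,j}(1-\al_i\al_j'p^{-s})^{-1}$. Here $\al_i$ and $\al_j'$ are the eigenvalues of Frobenius on the inertia invariants of $\pi_K$ and $\pi_{K'}$. So the series equals $L(s,\pi_K\otimes\pi_{K'})$ times at most four factors $1-\al p^{-s}$ with $|\al|=1$ for each $p\mid D_KD_{K'}$.

The representations $\pi_K$ and $\pi_{K'}$ are sums of monomial representations and have no common constituent. Hence $L(s,\pi_K\otimes\pi_{K'})$ is a product of Hecke $L$-functions of non-trivial characters, and it is entire. Its conductor divides $D_K^2D_{K'}^2\ll Q^8$. We apply Mellin inversion, shift to $\Re s=\eps$, and use the convexity bound.
\end{proof}

\subsection*{Thin sets of polynomials}

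\begin{proposition}\label{prop-thin}
Let $U,V\gg1$ and $1\le N\le Q^2$. Let $\CS\subset\CF$ be a set of polynomials with $a\ll A$ and $b\ll B$. Suppose that $b$ takes $O(V)$ values on $\CS$, and that for each of them $a$ lies in $O(1)$ intervals of length $U$. Then for each fixed integer $\ell\ge1$,
$$
\sum_{f\in\CS}|S_f(N)-\kappa_f|\ll Q^\eps\Big((UV)^{1-\frac1{2\ell}}+\frac{UV\,Q^{2/\ell}}{N^{1/2}}+V+\min(U,B)\Big).
$$
If \eqref{mu} holds, the first two terms may be replaced by $UVQ^{2\mu}N^{-1/2}$.
\end{proposition}

\begin{proof}
Let $\CS_0$ be the set of $f\in\CS$ with $q_f^2\le U$. For given $b$ and $q$, the congruence $q^2\mid b^2-3a$ leaves $O(U/q^2+1)$ values of $a$. It follows that
\begin{equation}\label{qsum}
\sum_{f\in\CS_0}q_f\ll Q^\eps UV .
\end{equation}
For fixed $b\ne3$ the number $q_f$ divides $b^3-27$, so it takes $O(Q^\eps)$ values. For $b=3$ we have $q_f\ll\sqrt A\ll B$. Hence $\CS\setminus\CS_0$ has $O(Q^\eps V+\min(U,B))$ elements. By Lemma \ref{lem-local}(a), each of them contributes $O(Q^\eps)$.

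For $f\in\CS_0$ we use \eqref{tail} with $\sigma=\frac12+\eps$ and write $\zeta_f(s)=\zeta(s)P_f(s)L(s,K)$. Under \eqref{mu}, the Phragm\'en--Lindel\"of principle and Lemma \ref{lem-local}(b) bound the integral by $Q^{2\mu+\eps}q_f^{1/2}N^{-1/2}$. Together with \eqref{qsum} this proves the last assertion.

For the unconditional bound put, for $M=1,2,4,\dots$,
$$
E_K(M,s)=\frac1M\sum_mc_K(m)\,(m/M)^{-s}\,\psi(m/M).
$$
Mellin inversion and the convexity bound give $E_K(M,s)\ll(Q/M)(QM)^\eps(1+|s|)^{O(1)}$ for $0\le\Re s\le2$. Hence $L(s,K)=\sum_MM^{1-s}E_K(M,s)$ on the line $\Re s=\sigma$, and the terms with $M>Q^6$ are negligible. Each remaining $M$ contributes
$$
\frac1{2\pi i}\int_{(\sigma)}\zeta(s)P_f(s)E_K(M,s)\,(N/M)^{s-1}\,\tilde\om(s)\,ds .
$$
If $M>N$, we move this integral to $\Re s=1+\eps$, passing a pole with residue $P_f(1)E_K(M,1)$. As $\tilde\om$ decays exponentially, the total contribution of $M$ is in either case
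\begin{equation}\label{dyad}
\ll Q^\eps\min(1,M/N)^{1/2}\sup_{0\le\Re s\le2}\ \sum_{f\in\CS_0}q_f^{1/2}|E_K(M,s)| .
\end{equation}

The relation $c_K(m)c_K(n)=\sum_{d\mid\gcd(m,n)}\chi_K(d)c_K(mn/d^2)$ shows that
$$
E_K(M,s)^\ell=M^{-\ell}\sum_{d^2m\le(2M)^\ell}z(d,m)\chi_K(d)c_K(m),
$$
with coefficients $z(d,m)\ll Q^\eps$ which do not depend on $K$. A given field $K$ belongs to only $O((\log Q)^2)$ polynomials in $\CS$. Indeed, they correspond to units whose logarithmic vectors have length $O(\log Q)$, and the shortest vector of the unit lattice of a cubic field has length $\gg1$. So Lemma \ref{lem-sieve} gives
$$
\sum_{f\in\CS_0}|E_K(M,s)|^{2\ell}\ll Q^\eps\big(1+Q^4UVM^{-\ell}\big).
$$
By H\"older's inequality and \eqref{qsum}, the sum over $f$ in \eqref{dyad} is
$$
\ll Q^\eps\big((UV)^{1-\frac1{2\ell}}+UVQ^{2/\ell}M^{-1/2}\big).
$$
We insert this in \eqref{dyad} and sum over the $O(\log Q)$ values of $M$.
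\end{proof}

\section{Prime Geodesic Theorem}
\subsection*{The main term}

Since $\la_1\la_2\la_3=1$, one has
\begin{equation}\label{roots}
|\la_1|=\al_1^{2/3}\al_2^{1/2},\qquad |\la_2|=\al_1^{-1/3},\qquad |\la_3|^{-1}=\al_1^{1/3}\al_2^{1/2}.
\end{equation}

\begin{lemma}\label{lem-mainterm}
If $w$ is bounded, measurable and compactly supported in $[1,\infty)^2$, then
$$
\frac14\iint_{\Delta>0}w(\al_1,\al_2)\sqrt\Delta\,da\,db=\CM(w).
$$
For the indicator function of $(1,T_1]\times(1,T_2]$ this equals
$$
\frac1{24}(T_1^2-1)(T_2-1)(T_2+3)+O(T_1T_2).
$$
\end{lemma}

\begin{proof}
For each of the four choices of signs of the roots, the Jacobian of $(a,b)$ with respect to $(\log|\la_1|,\log|\la_2|)$ is $\pm\sqrt\Delta$. By \eqref{roots} it follows that
\begin{equation}\label{jac}
da\,db=\frac{\sqrt\Delta}6\,\frac{d\al_1\,d\al_2}{\al_1\al_2}.
\end{equation}
Further,
$$
\Delta=\sum_{i\ne j}\Big(\frac{\la_i^2}{\la_j^2}+2\frac{\la_i}{\la_j}\Big)-2\sum_i(\la_i^3+\la_i^{-3})-6 .
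$$
The average of this over the four choices of signs is $\sum_{i\ne j}\la_i^2/\la_j^2-6$, which is the density in the definition of $\CM$. For the indicator function, the terms $t_1^2t_2^2$ and $t_1^2t_2$ give the stated polynomial and the others give $O(T_1T_2)$.
\end{proof}

Recall that $H(f)=\frac14\sqrt\Delta\,\kappa_f$. So the task is to show that $\kappa_f$ has mean value one. An integral $f$ is reducible only if $f(1)=0$ or $f(-1)=0$. Hence there are \emph{at most two reducible polynomials for each value of $b$}.

\subsection*{Smooth weights}

\begin{proof}[Proof of Theorem B]
Put
\begin{equation}\label{AB}
A=T_1^{2/3}T_2^{1/2},\qquad B=T_1^{1/3}T_2^{1/2},\qquad Q=T_1T_2 .
\end{equation}
On the support of $w$ one has $|\la_1/\la_2|\ge\sqrt2$ and $|\la_2/\la_3|\ge\sqrt2$, so that $\sqrt\Delta\asymp Q$. For each choice of signs, the map $(\log\al_1,\log\al_2)\mapsto(a/A,b/B)$ has bounded derivatives there, and its Jacobian is $\asymp1$ by \eqref{jac}. Therefore $W=w(\al_1,\al_2)\sqrt\Delta/Q$ is adapted to a tile of level $1$.

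Corollary \ref{cor-tile} with $N=\sqrt\Delta$ gives $\sum WS_f(\sqrt\Delta)=\iint W+O(Q^{1/2+\eps})$. The reducible polynomials contribute $O(BQ^\eps)$ by Lemma \ref{lem-local}(a), and $B\le Q^{1/2}$. For the others we have $S_f(\sqrt\Delta)=\kappa_f$. We multiply by $Q/4$ and apply Lemma \ref{lem-mainterm}.
\end{proof}

\subsection*{Tiling the region}

Let $T_1\ge1$ and $T_2\ge2$, and let
$$
\Om=\{(a,b)\in\R^2:\ \Delta>0,\ 1<\al_1\le T_1,\ \al_2\le T_2\}.
$$
The locus $\al_2=1$ has been included. This is harmless, since it has measure zero and contains no $f\in\CF$: if $\la_2=-\la_3$, then $\la_1=a$ is an integer.

On the closure of $\Om$ one has $|\la_3|\le|\la_2|\le1$. For large $|a|$ this gives $|a|\asymp|\la_1|=|\la_2\la_3|^{-1}$ and $b=\la_2^{-1}+\la_3^{-1}+O(1)$, and hence $b^2+|a|\asymp\la_3^{-2}$. The part of $\Om$ with $a\ll1$ is bounded and can be ignored. We cut the rest into pieces by the functions
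$$
\Psi(a,b)=\psi(|a|/A)\,\psi\big(\sqrt{b^2+|a|}/B\big),
$$
where $A,B$ are powers of two and $A$ is large. If the support of $\Psi$ meets $\Om$, then $|\la_1|\asymp A$ and $|\la_3|^{-1}\asymp B$ on the intersection. By \eqref{roots} we then have $B\ll A\ll B^2$ and $Q=AB\ll T_1T_2$. Fix such a pair $(A,B)$ and put $x=a/A$, $y=b/B$. The function $\Psi$ has bounded derivatives in $x,y$.

\begin{lemma}\label{lem-graphs}
There are $O(1)$ smooth functions $\phi_0,\phi_1,\dots$ on $|y|\le3$, bounded with all their derivatives, such that the following holds on the support of $\Psi$.
\begin{enumerate}[\rm(a)]
\item The boundary of $\Om$ lies on the graphs $x=\phi_j(y)$.
\item The function $\Delta/Q^2$ equals either $u$ or $(\phi_0(y)-x)\,u$, where $u\asymp1$ is smooth with bounded derivatives.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\Delta/(x^2Q^2)=y^2-4AB^{-2}x+E(x,y)$, where $E$ and its derivatives are $O(1/A)$ for $\frac14\le|x|\le4$. If $AB^{-2}$ is below a small constant, then $|y|\asymp1$ on the support of $\Psi$. So the first alternative of (b) holds, and we put $\phi_0=0$. Otherwise we cut off $E$ smoothly outside the range $\frac12\le|x|\le2$. The $x$-derivative of the right side is then $\asymp-1$ for all $x$, and the implicit function theorem gives the second alternative. This takes care of the part of the boundary with $\Delta=0$.

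If $\al_1\in\{1,T_1\}$, then $\la_2$ is one of four constants $t$, and $|t|\asymp B/A$. The equation $f(t)=0$ reads
$$
x=\frac B{At}\,y+\frac{t-t^{-2}}A,
$$
which has bounded coefficients.

If $\al_2=T_2$, then $\la_2=c\la_3$ with $c=\pm\sqrt{T_2}$ and $|c|\asymp B^2/A$. Write $\la_3^{-1}=Bv$ with $|v|\asymp1$. Then
$$
y=\Big(1+\frac1c\Big)v+\frac c{B^3v^2},\qquad x=\frac{B^2}{cA}\,v^2+\frac{1+c}{ABv}.
$$
Since $|c|\ge\sqrt2$ and $cB^{-3}\ll Q^{-1}$, we have $dy/dv\asymp1$. So on each of the two branches $x$ is a function of $y$ with bounded derivatives. We extend it to $|y|\le3$ by a smooth cut-off.
\end{proof}

Put $\psi_1(x)=\sum_{j\ge0}\psi(|x|/2^j)$, and $\psi_Z(x)=\psi(Z|x|)$ for $Z=2,4,8,\dots$. These functions sum to one for $x\ne0$. For each tuple $(Z_j)$ of powers of two with $1\le Z_j\le\sqrt Q$ put
\begin{equation}\label{W}
W={\bf1}_\Om\,\Psi\,\frac{\sqrt\Delta}Q\prod_j\psi_{Z_j}\big(x-\phi_j(y)\big),\qquad Z=\max_jZ_j .
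\end{equation}
This function is smooth, because its support avoids the boundary of $\Om$.

\begin{lemma}\label{lem-tiling}
The function $W$ is a sum of $O(\sqrt Z)$ functions adapted to tiles of level $Z$. On each of them, $N=\sqrt\Delta$ satisfies the hypothesis of Corollary \ref{cor-tile} with $Q/\sqrt Z\ll N_0\ll Q$.
\end{lemma}

\begin{proof}
Choose $i$ with $Z_i=Z$ and put $d_j=\phi_i-\phi_j$. On the support of $W$ we have $|x-\phi_j(y)|\asymp1/Z_j$, and therefore $d_j(y)\ll1/Z_j$.

We split $W$ by a smooth partition of unity in $y$ into $O(\sqrt Z)$ pieces, each supported over an interval $I$ of length $Z^{-1/2}$. For one such piece put
$$
\Lambda=\max\Big(\sqrt Z,\ \max_jZ_j\sup_I|d_j'|\Big)\ll Z .
$$
We claim that $y$ is confined to an interval of length $O(1/\Lambda)$. This is clear if $\Lambda\ll\sqrt Z$. Otherwise $\sup_I|d_j'|=\Lambda/Z_j$ for some $j$, and this exceeds a large multiple of $Z^{-1/2}$. As $d_j''$ is bounded, $|d_j'|\asymp\Lambda/Z_j$ on all of $I$. The claim now follows from $d_j(y)\ll1/Z_j$.

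Let $y_0$ be a value of $y$ on the support of the piece. Put $\xi'=Z(x-\phi_i(y))$ and $\eta=\Lambda(y-y_0)$. Both are bounded on the support. The functions
$$
Z_j\big(x-\phi_j(y)\big)=\frac{Z_j}Z\,\xi'+Z_jd_j(y)
$$
have bounded derivatives in $\xi',\eta$, since $Z_j|d_j'|\le\Lambda$ and $Z_j\le\Lambda^2$. By Lemma \ref{lem-graphs}(b) the same is true of $\sqrt\Delta/N_0\asymp1$, where $N_0$ is $Q$ or $Q/\sqrt{Z_0}$.

Finally, define $\xi$ like $\xi'$, with $\phi_i$ replaced by its tangent at $y_0$. As $Z\le\Lambda^2$, the difference $\xi-\xi'$ is a function of $\eta$ which is bounded with all its derivatives. So the piece is adapted to the coordinates $(\xi,\eta)$, and these form a tile with $V=B/\Lambda$.
\end{proof}

\subsection*{The error term}

\begin{proof}[Proof of Theorem A, parts (a) and (b)]
By Lemma \ref{lem-mainterm} it suffices to show, for each of the $O((\log T_1T_2)^2)$ pairs $(A,B)$, that
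$$
\sum_{f\in\CF\cap\Om}\Psi\,\frac{\sqrt\Delta}Q\,\kappa_f=\iint_\Om\Psi\,\frac{\sqrt\Delta}Q\,da\,db+O(Q^{\theta-1+\eps}).
$$
The $O(Q^\eps)$ functions \eqref{W} add up to ${\bf1}_\Om\Psi\sqrt\Delta/Q$, except where $x-\phi_j(y)\ll Q^{-1/2}$ for some $j$. The exceptional set has area $O(Q^{1/2})$ and contains $O(B(AQ^{-1/2}+1))=O(Q^{1/2})$ integral points. By Lemma \ref{lem-local}(a) it may be discarded. So it is enough to prove, for each $W$, that
$$
\mathcal E=\sum_{f\in\CF}W\kappa_f-\iint W\,da\,db\ll Q^{\theta-1+\eps}.
$$

Let $N$ be either $\sqrt\Delta$ or a constant $N_0\in[1,Q^2]$. We sum Corollary \ref{cor-tile} over the tiles of Lemma \ref{lem-tiling} and remove the $O(B)$ reducible polynomials. This gives
\begin{equation}\label{E}
\mathcal E\ll Q^\eps\Big(\frac{N_0Z^2}{Q^{1/2}}+Q^{1/2}+\frac Q{ZN_0^{1/2}}\Big)+\sum_{f\in\CS}|S_f(N)-\kappa_f| ,
\end{equation}
where $\CS$ is the set of $f\in\CF$ in the support of $W$. For constant $N$, Proposition \ref{prop-thin} applies to $\CS$ with $U=A/Z$ and $V=B$. Note that $UV=Q/Z$ and $B\ll Q^{1/2}$.

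(b) Take $N=Q^{1+4\mu/3}Z^{-2}$. Then
$$
\mathcal E\ll Q^\eps\Big(\frac{NZ^2}{Q^{1/2}}+Q^{1/2}+\frac{Q^{1+2\mu}}{ZN^{1/2}}\Big)\ll Q^{\frac12+\frac43\mu+\eps}.
$$

(a) If $Z\le Q^{4/29}$, take $N=\sqrt\Delta$. The last sum in \eqref{E} vanishes by Proposition \ref{prop-cnf}, and
$$
\mathcal E\ll Q^{1/2+\eps}Z^2\le Q^{45/58+\eps}.
$$
If $Z>Q^{4/29}$, take $N=Q^{19/15}Z^{-2}$ and $\ell=5$. Then
$$
\mathcal E\ll Q^\eps\Big(\frac{NZ^2}{Q^{1/2}}+Q^{1/2}+\Big(\frac QZ\Big)^{9/10}+\frac{Q^{7/5}}{ZN^{1/2}}\Big)\ll Q^\eps\big(Q^{23/30}+Q^{45/58}\big).
$$
Since $\frac{23}{30}<\frac{45}{58}=\frac{103}{58}-1$, the proof is complete.
\end{proof}

\begin{proof}[Proof of Theorem A, part (c)]
Let $T_1=n^3$ for an integer $n\ge1$, and let $0<\delta\le1$. Suppose that some $f\in\CF$ has $T_1<\al_1\le(1+\delta)T_1$ and $\al_2\le T_2$. Let $t=\pm1/n$ have the sign of $\la_2$. By \eqref{roots},
$$
|t-\la_1|\ll n^2\sqrt{T_2},\qquad |t-\la_2|\le\delta/n,\qquad |t-\la_3|\le2/n .
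$$
As $n^3f(t)$ is a non-zero integer, we get $n^{-3}\le|f(t)|\ll\delta\sqrt{T_2}$.

Hence $\vartheta(\,\cdot\,,T_2)$ is constant on $[T_1,T_1+cT_2^{-1/2}]$ for an absolute constant $c>0$. Over this interval the main term increases by $\gg T_1T_2^{3/2}$. So the error term is $\gg T_1T_2^{3/2}$ at one of the two endpoints. Now fix $n$, as large as desired, and let $T_2\to\infty$.
\end{proof}

\subsection*{Small boxes}

\begin{proof}[Proof of Theorem C]
Define $A,B,Q$ by \eqref{AB}. We may assume that $Q$ is large and that $\eps_0\le\frac16$. Put $Y=Q^{\eps_0}$. After subdividing the box we may assume that $\delta_1\asymp Y/A$ and $\delta_2\asymp Y/B$. Then $\delta_1\ll\delta_2\ll Q^{-1/6}$, because $B\ge Q^{1/3}$.

Fix the signs of the roots and let $\Om$ be the corresponding region in the $(a,b)$-plane. On $\Om$ the function $\sqrt\Delta\asymp Q$ is constant up to a factor $1+O(\delta_2)$. By \eqref{jac} the area of $\Om$ is $|\Om|\asymp Q\delta_1\delta_2\asymp Y^2$. By Lemma \ref{lem-mainterm} it suffices to show that
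\begin{equation}\label{goal}
\sum_{f\in\CF\cap\Om}\kappa_f=|\Om|+O(Y^{2-\eta'})
\end{equation}
for some $\eta'>0$ depending only on $\eps_0$.

The coordinate $b$ varies by $O(\delta_2B)=O(Y)$ on $\Om$. Let $t$ be one of the values of $\la_2$ on $\Om$, so that $|t|\asymp B/A$. The equation $f(\la_2)=0$ gives
$$
a-\frac bt=\la_2-\la_2^{-2}+b\Big(\frac1{\la_2}-\frac1t\Big).
$$
This varies by $O(\delta_1(A^2/B^2+A))=O(Y)$. So if $j$ is an integer nearest to $1/t$, the unimodular map $(a,b)\mapsto(a-jb,b)$ takes $\Om$ into a square of side $O(Y)$.

The set $\Om$ is semialgebraic of bounded complexity. By Davenport's lemma \cite{Dav}, each residue class modulo $m$ has $|\Om|/m^2+O(Y/m+1)$ points in $\Om$. Therefore
$$
\sum_{(a,b)\in\Om\cap\Z^2}r_f(m)=\bar r(m)\big(|\Om|+O(Ym+m^2)\big).
$$
Take $N=Y^{1/2}$. Using \eqref{mean} and removing the $O(Y)$ reducible polynomials, we get
$$
\sum_{f\in\CF\cap\Om}S_f(N)=|\Om|+O(Q^\eps Y^{7/4}).
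$$
Choose an integer $\ell\ge16/\eps_0$, so that $Q^{2/\ell}\le Y^{1/8}$. Proposition \ref{prop-thin} with $U\asymp V\asymp Y$ gives
$$
\sum_{f\in\CF\cap\Om}|S_f(N)-\kappa_f|\ll Q^\eps\big(Y^{2-1/\ell}+Y^{15/8}\big).
$$
For $\eps$ small enough this proves \eqref{goal}.

For the last assertion, note that the box $[T_1,2T_1]\times[T_2,2T_2]$ contains the invariants $(\al_1,\al_2)$ of only $O(Q)$ integral polynomials, since these have $a\ll A$ and $b\ll B$. It splits into $\asymp Q/c^2$ boxes with $\delta_1\asymp c/A$ and $\delta_2\asymp c/B$. If the constant $c$ is small, most of these boxes have $\vartheta(w)=0$, whereas $\CM(w)>0$.
\end{proof}

\end{document}
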